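\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{quest}[theo]{Question}
\newtheorem{definition}[theo]{Definition}
\newtheorem{clm}[theo]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\bf #1:}\ }{\hfill$\Box$\par\medskip}

\begin{document}

\title{Optimal Resilience to Corruption in Unknown Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study sparse networks in which some of the $n$ nodes are corrupt and behave adversarially. Alon, Mossel and Pemantle showed that on a strong expander a truthful majority suffices to tell almost all truthful nodes from corrupt ones, provided every node can audit its neighbors without error. Without audits one is left with the problems of almost-everywhere transmission and agreement, posed by Dwork, Peleg, Pippenger and Upfal in 1986. On general bounded-degree expanders, the known protocol that withstands a linear number of corrupt nodes needs the whole graph and exponential time. The known protocols for an unknown graph withstand only $o(n/\log n)$ corrupt nodes.

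We show that the optimal thresholds can be reached without audits, without knowledge of the graph, and in deterministic polynomial time. On every sufficiently strong bounded-degree expander, almost all truthful nodes can exchange messages without error when a $1/2-\eps$ fraction of the nodes is corrupt, and can reach agreement when a $1/3-\eps$ fraction is corrupt. Neither constant can be improved. On an arbitrary bounded-degree expander the protocols withstand a linear number of corrupt nodes, which disproves a conjecture of Augustine, Dufoulon and Pandurangan. The main tool is a semidefinite program of polynomial size, indexed by walks of logarithmic length.
\end{abstract}

\section{Introduction}

We study how the truthful members of a network can work together when many other members are corrupt. Each agent talks to a bounded number of neighbors, so nearly everything it hears has passed through other agents. Corrupt agents may alter what they relay, speak in the name of truthful agents, invent agents that do not exist, and coordinate all of this. The goal is for almost all truthful agents to hear each other correctly and to reach common decisions.

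Alon, Mossel and Pemantle \cite{AMP} approached such networks through \emph{corruption detection}, in the model of Preparata, Metze and Chien \cite{PMC}. There each agent audits its neighbors and a central agency collects the reports. They proved that on a $d$-regular Ramanujan graph with a truthful majority the agency can classify all but $O(|B|/d)$ agents, where $B$ is the set of corrupt ones. They also pointed out the assumptions that limit this result. The audits of truthful agents must be perfect, and the agency must be trustworthy and must hear from everyone. Their distributed version dispenses with the agency, but it depends on the audits to decide whom to listen to. They contrasted their result with the work of Dwork, Peleg, Pippenger and Upfal \cite{DPPU}, which has no audits and allows only a small fraction of corrupt nodes.

In this paper there are no audits and no agency, and nobody knows the network. We show that expansion alone still lets the truthful agents overcome a corrupt fraction arbitrarily close to one half.

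\subsection{Formal Definitions and Main Results}

Graphs are undirected and may have loops and parallel edges. Neighbors are counted with multiplicity. An \emph{$(n,d,\lambda)$-graph} has $n$ vertices, its adjacency matrix $A$ has row sums $d$, and all eigenvalues of $A$ other than the largest have absolute value at most $\lambda$. Throughout, $\theta>0$ is a rational number with $\lambda\le\theta d$. For Ramanujan graphs \cite{LPS} one can take $\theta=O(1/\sqrt d)$.

\begin{definition}[Network]
The nodes of a graph $G$ have distinct \emph{names}, and we identify the vertex set $V$ with a subset of $[N]=\{1,\dots,N\}$, where $N\geq 2$. The set $V$ is partitioned into the \emph{truthful} nodes $T$ and the \emph{corrupt} nodes $B$. Nodes exchange messages with their neighbors in synchronous rounds. Truthful nodes follow the protocol. Corrupt nodes see the whole state of the network, have unlimited computing power, and send whatever they like. A node $v$ initially knows its name, the name at the other end of each of its edges, and the parameters $N,d,\theta,\eps$. We write $\Gamma(v)\in[N]^d$ for its list of neighbors.
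\end{definition}

A node is not given $G$, $V$, $n$ or $|B|$. We regard $d,\theta,\eps$ as rational constants. \emph{Polynomial time} means that the computation and communication of each truthful node are polynomial in $N$ and in the length of its input. With names of $O(\log n)$ bits this is polynomial in $n$.

\begin{definition}[Transmission]
A \emph{transmission scheme} consists of a \emph{set-up}, run once, followed by any number of \emph{sessions}. The set-up leaves each truthful node $r$ with a \emph{directory} $D_r\subseteq[N]$. In a session each truthful node $v$ is given a message $m_v\in\{0,1\}^\ell$, and each truthful $r$ outputs a string for every name in $D_r$.

An execution of the set-up has \emph{speakers} $S$ and \emph{listeners} $R$, where $S\subseteq R\subseteq T$, if the following holds for all $s\in S$ and $r\in R$. The name $s$ is in $D_r$, and in every later session, whatever the messages are and whatever the corrupt nodes do, $r$ outputs $m_s$ for $s$. The \emph{phantoms} are the names in $\Phi=\bigcup_{r\in R}D_r\setminus V$.
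\end{definition}

Our main result is the following.

\begin{theo}\label{t:main}
Let $0<\eps<1/2$ and $\theta\le10^{-5}\eps^3$. For every $d$ there is a deterministic polynomial-time transmission scheme, whose set-up and sessions take $O(\eps^{-1}\log N)$ rounds each, with the following property. On every $(n,d,\lambda)$-graph with $\lambda\le\theta d$, if $|B|\le(1/2-\eps)n$, then every execution of the set-up has speakers and listeners satisfying
\begin{equation}\label{e:main}
|T\setminus R|\le\frac{128\,\theta^2}{\eps^2}|B|,\qquad
|T\setminus S|+|\Phi|\le\frac{3000\,\theta}{\eps^2}|B|.
\end{equation}
If the nodes are given $G$, then one can take $S=R$ and $\Phi=\emptyset$.
\end{theo}

A few remarks are in order.
\begin{enumerate}
\item On a Ramanujan graph, for fixed $\eps$, all but $O(|B|/d)$ truthful nodes are listeners. This is the order of the loss in \cite{AMP}. It is optimal, since $t$ corrupt nodes can surround any $\lfloor t/d\rfloor$ others.
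\item The set $S$ is fixed once the set-up ends, although the nodes do not know it. From then on the speakers are in effect joined by a complete network.
\item The exponent in the running time is $O(\eps^{-1}\log d)$. We have not tried to optimize it or the constants.
\end{enumerate}

In the problem of \emph{agreement with $k$ exceptions}, each truthful node starts with a bit. All but at most $k$ truthful nodes must output the same bit, and that bit must be the input of some truthful node.

\begin{theo}\label{t:agree}
There is an absolute constant $C$ such that for every $\theta\le1/C$ and every $d$ there is a deterministic polynomial-time protocol with the following property. On every $(n,d,\lambda)$-graph with $\lambda\le\theta d$, if $|B|\le(1/3-C\theta)n$, it reaches agreement with $C\theta^2|B|$ exceptions. If the nodes are given $G$, it suffices that $|B|\le(1/3-C\theta^2)n$.
\end{theo}

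The thresholds $1/2$ and $1/3$ cannot be improved, nor even attained.

\begin{prop}\label{p:lower}
Let $G$ be any $d$-regular graph on $n\geq n_0(d)$ vertices. Consider deterministic protocols in which the nodes are given $G$ and have unlimited time.
\begin{enumerate}
\item[(a)] For every transmission scheme there are a set $B$ with $|B|<n/2$ and an execution of the set-up in which, however $S$ and $R$ are chosen, at most a $\frac12+\frac d{2(n-1)}$ fraction of the ordered pairs of distinct truthful nodes lie in $S\times R$.
\item[(b)] No protocol reaches agreement with fewer than $n/8$ exceptions against all corrupt sets of size $\lceil(\frac13-\frac1{9d+3})(n+1)\rceil$.
\end{enumerate}
\end{prop}

In particular, on a known Ramanujan graph of large degree, the corrupt fraction at which agreement breaks down is $1/3-\Theta(1/d)$.

\subsection{Results for general expanders}

A simple graph has \emph{expansion} at least $h$ if every set $X$ of at most $n/2$ vertices has at least $h|X|$ outgoing edges. If we do not insist on the optimal thresholds, any constant expansion suffices, and some expansion is necessary.

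\begin{theo}\label{t:general}
For all $d_0$ and $h>0$ there are $c_1,C_1>0$, a transmission scheme with $O(\log N)$ rounds per set-up and session, and an agreement protocol, both deterministic and polynomial-time, with the following property. On every graph of maximum degree at most $d_0$ and expansion at least $h$, if $|B|\le c_1n$, then $|T\setminus S|+|\Phi|\le C_1|B|$, and agreement is reached with $C_1|B|$ exceptions. The nodes need only know their own names and $N,d_0,h$.

Conversely, if a graph admits any transmission scheme with $|T\setminus S|\le C_1|B|$ whenever $|B|\le c_1n$, then its expansion is at least $\min\{c_1,1/(C_1+1)\}$.
\end{theo}

\subsection{Relation to Corruption Detection}

Without audits the corrupt nodes cannot be identified, since they may simply follow the protocol. Theorem~\ref{t:main} shows that the truthful nodes can communicate without identifying them. It also replaces the agency, whatever the quality of the audits, since a single session delivers the reports of all speakers to every listener.

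The results also measure what audits are worth. With audits a majority of one suffices \cite{AMP}. Without them it does not, by Proposition~\ref{p:lower}(a), but any fixed margin $\eps$ does. Finally, Alon, Mossel and Pemantle asked for criteria for corruption detection in terms of expansion. For the audit-free problem on bounded-degree graphs, Theorem~\ref{t:general} gives a necessary and sufficient criterion, up to constants.

\subsection{Related Work}

The model of \cite{AMP} was studied further by Jin, Mossel and Ramnarayan \cite{JMR}, who treated general graphs, and by Alweiss \cite{Alw}, who treated noisy audits. Both works keep the central agency.

Almost-everywhere agreement was introduced in \cite{DPPU}, where $O(n/\log n)$ faults are tolerated on a suitable network of bounded degree. Upfal \cite{Up} tolerated a small constant fraction of faults on strong bounded-degree expanders, using exponential local computation. Efficient protocols for a constant fraction of faults were then found for randomly placed faults \cite{BR}, and for specially designed networks of logarithmic or polylogarithmic degree \cite{KSSV,CGO,JRV,BMV}. Among these, King, Saia, Sanwalani and Vee \cite{KSSV} reach the threshold $1/3-\eps$ with a randomized protocol. Bafna and Minzer \cite{BM} constructed networks of constant degree, from high-dimensional expanders, that tolerate a small constant fraction of faults with polylogarithmic work per message. Their protocol is far more economical than ours, but it is tied to their networks. To our knowledge, no polynomial-time protocol for a linear number of worst-case faults was known on a general bounded-degree expander, even a known one.

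All these protocols assume that the nodes know the graph, and Dwork et al.\ asked whether this is essential. For unknown expanders, Augustine, Pandurangan and Robinson \cite{APR} tolerated $\sqrt n/\mathrm{polylog}\,n$ corrupt nodes. Augustine, Dufoulon and Pandurangan \cite{ADP} raised this to $o(n/\log n)$, with a randomized protocol that has $o(n)$ exceptions. They conjectured that no protocol using only local knowledge can tolerate $\omega(n/\log n)$ corrupt nodes in a sparse network. Theorem~\ref{t:general} disproves this. Their model allows only short messages, but this does not affect the conclusion. Our message lengths are fixed in advance, so the messages can be sent bit by bit in polynomially many rounds. Their protocols do use fewer rounds in that model. For the related task of estimating $\log n$ in an unknown expander, Chatterjee, Pandurangan and Robinson \cite{CPR} tolerate $n^{1-\gamma}$ corrupt nodes, for any fixed $\gamma>0$.

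\subsection{Techniques}

Once $|B|\gg n/\log n$, most walks between two distant nodes can be made to pass through a corrupt node, so a plain vote among walks fails. Following \cite{DPPU,Up}, we work with \emph{cores}, which are sets that contain most neighbors of each of their members. The truthful nodes contain a large core, and any two cores meet in a connected graph. Upfal's receiver searches for a core all of whose paths tell the same story. That search is the exponential step. Our proof has three parts.

\begin{itemize}
\item We replace the search by a sum-of-squares relaxation \cite{Las,Par}. The monomials that matter have logarithmic degree, but they are products along walks, so there are only polynomially many of them. To prove connectivity inside the relaxation, we run a random walk that moves only within the intersection of the true core and the hypothetical one, and stays put otherwise. Its distribution is a polynomial in the unknowns, and its convergence follows from inequalities between quadratic forms. The true graph appears only in this analysis, so the receiver need not know it. The use of a spectral gap to analyze a semidefinite program is in the spirit of \cite{AKKSTV}.
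\item Near the threshold $1/2$, a consistent core may consist mostly of corrupt nodes, so no single core is a good answer. We maximize a concave function that spreads the solution over the cores and charges for every name it uses. Forcing coverage in this way is an idea from list-decodable learning \cite{KKK,RY}.
\item The result is a table with few errors, but the errors vary between receivers and between sessions. We remove them by a vote, followed by majority decoding in the style of \cite{DPPU,SS}.
\end{itemize}

\section{Proofs}

This section proves Theorems~\ref{t:main} and~\ref{t:agree} and Proposition~\ref{p:lower}. Theorem~\ref{t:general} is proved in Section~\ref{s:general}. In Subsections \ref{s:cores}--\ref{s:trans} we assume the hypotheses of Theorem~\ref{t:main}. Put $A'=A-\frac dnJ$, where $J$ is the all-ones matrix, so that $\|A'\|\le\theta d$.

\subsection{Cores}\label{s:cores}

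The first lemma is a standard form of the expander mixing lemma.

\begin{lemma}\label{l:mix}
Let $X,Y\subseteq V$ and $\gamma>0$. If every vertex of $X$ has at least $(|Y|/n+\gamma)d$ neighbors in $Y$, then $|X|\le\theta^2\gamma^{-2}|Y|$.
\end{lemma}

\begin{pf}
The vector $A'\one_Y$ has squared norm at most $\theta^2d^2|Y|$, and its entries on $X$ are at least $\gamma d$.
\end{pf}

A \emph{core} is a set of vertices each of which has at least $(1+\eps)d/2$ neighbors in the set. Put $\kappa=128\theta^2/\eps^2$, and note that $\kappa\le\eps/4$.

\begin{lemma}\label{l:core}
If $Z\subseteq V$ and $|Z|\le(1/2-3\eps/4)n$, then deleting at most $\kappa|Z|$ vertices from $V\setminus Z$ leaves a core.
\end{lemma}

\begin{pf}
Starting from $V\setminus Z$, repeatedly delete a vertex with fewer than $(1+\eps)d/2$ remaining neighbors. Suppose that the set $X$ deleted so far has $|X|\le\kappa|Z|$, and that $v$ is deleted next. The set $Y=Z\cup X$ satisfies $|Y|\le2|Z|$ and $|Y|\le(1/2-5\eps/8)n$. Every vertex of $X\cup\{v\}$ has more than $(1-\eps)d/2$ neighbors in $Y$. Lemma~\ref{l:mix} with $\gamma=\eps/8$ gives $|X|+1\le64\theta^2\eps^{-2}|Y|\le\kappa|Z|$. The lemma follows by induction.
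\end{pf}

Apply the lemma with $Z=B$, and fix the resulting core $P\subseteq T$. Writing $b=n-|P|$, we have
\begin{equation}\label{e:P}
|T\setminus P|\le\kappa|B|,\qquad b\le2|B|,\qquad b\le(1/2-7\eps/8)n.
\end{equation}
The nodes of $P$ will be the listeners.

\subsection{Decoding a view}\label{s:decode}

A \emph{record} is a triple $(i,\Gamma,m)$ consisting of a name $i\in[N]$, a list $\Gamma\in[N]^d$ and a message $m\in\{0,1\}^\ell$. The \emph{true record} of a truthful node $v$ is $c(v)=(v,\Gamma(v),m_v)$. Suppose a node $r$ outputs at most one record for each name. A name $i$ is an \emph{error} of $r$ if $i\in P$ and $r$ does not output $c(i)$, or if $i\notin V$ and $r$ outputs a record for $i$.

\begin{prop}\label{p:gossip}
There is a deterministic polynomial-time protocol of $O(\eps^{-1}\log N)$ rounds in which every $r\in P$ has at most $\eta:=720\,\theta|B|/\eps$ errors.
\end{prop}

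The rest of this subsection proves the proposition. Set
\[
\tau=5\theta/\eps\le1/4,\qquad K=\lceil8\eps^{-1}\ln(100N^2)\rceil,\qquad L=2K+1,\qquad \zeta=(1-\eps/8)^KN^2\le1/100 .
\]

\paragraph{Views.}
A \emph{view} of depth $0$ is a single node labeled by a record. A view of depth $k+1$ consists of a root labeled by a record $(i,\Gamma,m)$ and $d$ subtrees. Each subtree is a view of depth $k$, and the name at the root of the $j$-th subtree is the $j$-th entry of $\Gamma$.

A truthful node $v$ starts with the view of depth $0$ labeled $c(v)$. In each of $L$ rounds it sends its current view to all its neighbors, and then forms a new view with root $c(v)$ whose subtrees are the views it received. If what arrives from a neighbor $u$ is not a view of the right depth with $u$ as its root name, $v$ substitutes a fixed view of that kind. A view of depth $L$ has $N^{O(\eps^{-1}\log d)}$ nodes. There is no further communication.

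Fix $r\in P$ and consider its final view. For a node $w$ of this tree, let $\rho(w)$ be its label and let the \emph{path} of $w$ be the sequence of names from the root to $w$. Induction on the depth gives the following.
\begin{itemize}
\item[$(*)$] Every walk in $G[P]$ that starts at $r$ and has length at most $L$ is the path of some node. Conversely, if all names on the path of $w$ are in $P$, then this path is a walk in $G[P]$, and $\rho(w)=c(v)$, where $v$ is its last vertex.
\end{itemize}

\paragraph{The program.}
Introduce variables $x_i$ and $y_i$ for $i\in[N]$, and a variable $z_c$ for each record $c$ that occurs in the view. Their intended meanings are that $i$ is in the core, that $i$ exists, and that $c$ is the true record of a core node. We set $x_r=1$ and work with multilinear polynomials, so every variable equals its own square.

For a node $w$, let $x_w$ be the product of the $x_i$ over the names $i$ on its path. An \emph{atom} is the constant $1$, a variable, or one of the monomials $x_w$. Let $\cF_j$ be the real span of all products of $j$ atoms. The dimension of $\cF_6$ is polynomial in $N$. Call a linear functional $\pE:\cF_6\to\mathbb R$ \emph{admissible} if it satisfies the following conditions.
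\begin{itemize}
\item[(A1)] $\pE[1]=1$, the value of $\pE$ on each monomial lies in $[0,1]$, and $\pE[g^2]\ge0$ for all $g\in\cF_3$.
\item[(A2)] $\pE[g\,x_w(1-z_{\rho(w)})]=0$ for every node $w$ and all $g\in\cF_2$.
\item[(A3)] For every record $c=(i,\Gamma,m)$ in the view and all $g\in\cF_1$,
\[
\pE\Big[g^2z_c\Big(\sum_{j\in\Gamma}x_j-\frac{(1+\eps)d}2\Big)\Big]\ge0,
\qquad\text{and}\qquad \pE[g\,z_c(1-y_j)]=0\ \text{ for all }j\in\Gamma .
\]
\item[(A4)] For every name $i$, the numbers $p_i=\pE[x_i]$ and $q_i=\pE[y_i]$ satisfy $\sum_c\pE[z_c]\le p_i\le q_i$, where the sum is over the records in the view with name $i$.
\end{itemize}
These are linear and semidefinite constraints of polynomial size, and $r$ can write them down from its view. Let $\pE^*$ be evaluation at the point where $x=\one_P$, $y=\one_V$, and $z_c=1$ exactly when $c=c(v)$ for some $v\in P$. Then $\pE^*$ is admissible: (A2) holds by $(*)$, and (A3) holds because $P$ is a core.

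The node $r$ finds an admissible $\pE$ that maximizes the concave function
\[
\Psi(\pE)=\sum_{i\in[N]}\Big(p_i+\frac{\min(p_i,\tau)}{\tau}-\frac{q_i}{\tau^2}\Big).
\]
For each name $i$ that occurs in the view and has $p_i\ge\tau/2$, it outputs a record $c$ with name $i$ for which $\pE[z_c]$ is largest. We first assume that the optimization is exact, and deal with precision at the end.

\paragraph{A walk inside the relaxation.}
The objects defined next depend on $G$ and $P$ and are used only in the analysis. For $v\in V$ put $a_v=x_v$ if $v\in P$, and $a_v=0$ otherwise. For $v\in P$ write $z_v$ for $z_{c(v)}$, with $z_v=0$ if $c(v)$ does not occur in the view. Put
\[
\delta_v=\sum_{u\in V}A_{uv}(1-a_u),\qquad \Delta=n-\sum_{v\in P}p_v .
\]
Define vectors of polynomials $\varphi_0,\dots,\varphi_K$, indexed by $V$, by $\varphi_0=n\one_{\{r\}}$ and
\begin{equation}\label{e:walk}
\varphi_{k+1}(v)=\varphi_k(v)-\frac1{2d}\sum_{u\in V}A_{uv}\,a_ua_v\big(\varphi_k(v)-\varphi_k(u)\big).
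\end{equation}

\begin{clm}\label{c:support}
We have $\sum_v\varphi_k(v)=n$, and $\varphi_k(v)=0$ for $v\notin P$. For $v\in P$, the polynomial $\varphi_k(v)$ is a linear combination of monomials $x_w$, where the path of $w$ is a walk in $G[P]$ from $r$ to $v$ of length at most $2k$. In particular $\varphi_k(v)\in\cF_1$ and $a_v\varphi_k(v)=\varphi_k(v)$.
\end{clm}

\begin{pf}
The summands in (\ref{e:walk}) are antisymmetric in $u,v$, and they vanish unless $u,v$ are adjacent vertices of $P$. This gives the first two assertions. For such $u,v$, multiplying by $x_ux_v$ turns the monomial of a walk ending at $u$ into that of the walk extended by the step to $v$. It turns the monomial of a walk ending at $v$ into that of the walk extended by the steps to $u$ and back. Now use induction and $(*)$.
\end{pf}

We will use repeatedly that $\pE$ is nonnegative on any positive semidefinite quadratic form evaluated at elements of $\cF_3$, since such a form is a sum of squares. Inner products and norms of vectors of polynomials are the usual sums over $V$. Let $E_k=\pE\|\varphi_k-\one\|^2$.

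\begin{clm}\label{c:energy}
Every admissible $\pE$ satisfies $E_K\le\zeta+12\Delta/\eps^2$.
\end{clm}

\begin{pf}
Fix $k<K$ and write $\varphi=\varphi_k$ and $\psi=\varphi-\one$. By Claim~\ref{c:support}, the entries of $\psi$ sum to zero. Put
\[
f_{uv}=a_ua_v(\varphi(v)-\varphi(u)),\qquad Q=\frac12\sum_{u,v}A_{uv}f_{uv}^2 .
\]
Since $f_{uv}=-f_{vu}$ and $(a_ua_v)^2=a_ua_v$, we have $\sum_{u,v}A_{uv}f_{uv}\psi(v)=Q$. Hence
\[
\|\varphi_{k+1}-\one\|^2=\|\psi\|^2-\frac Qd+\frac1{4d^2}\sum_v\Big(\sum_uA_{uv}f_{uv}\Big)^2 .
\]
By the Cauchy--Schwarz inequality, $d\sum_uA_{uv}f_{uv}^2-(\sum_uA_{uv}f_{uv})^2$ is a positive semidefinite form in the $f_{uv}$. Therefore
\begin{equation}\label{e:step}
E_{k+1}\le E_k-\pE[Q]/(2d).
\end{equation}

We now bound $\pE[Q]$ from below. Using $a_v\varphi(v)=\varphi(v)$,
\[
Q=\sum_v\varphi(v)^2(d-\delta_v)-\langle\varphi,A\varphi\rangle
=\langle\psi,(dI-A')\psi\rangle-\sum_{v\in P}\varphi(v)^2\delta_v .
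\]
The matrix $\theta dI-A'$ is positive semidefinite, so
\begin{equation}\label{e:gap}
\pE[Q]\ge(1-\theta)dE_k-\sum_{v\in P}\pE[\varphi(v)^2\delta_v].
\end{equation}

Fix $v\in P$. By Claim~\ref{c:support}, $(*)$ and (A2), we have $\pE[\varphi(v)^2\delta_v]=\pE[\varphi(v)^2z_v\delta_v]$. (If $z_v=0$, then $\varphi(v)=0$.) For every $g\in\cF_1$, the polynomial $g^2z_v\delta_v=\sum_uA_{uv}(gz_v(1-a_u))^2$ is a sum of squares of elements of $\cF_3$. Also
\[
\Big(1+\frac\eps2\Big)\psi(v)^2+\Big(1+\frac2\eps\Big)-\varphi(v)^2=\frac\eps2\Big(\psi(v)-\frac2\eps\Big)^2 .
\]
It follows that
\begin{equation}\label{e:split}
\pE[\varphi(v)^2\delta_v]\le\Big(1+\frac\eps2\Big)\pE[\psi(v)^2z_v\delta_v]+\frac3\eps\,\pE[z_v\delta_v].
\end{equation}
For the first term on the right, use the identity
\[
(1-\eps)d-\delta_v=\Big(\sum_{j\in\Gamma(v)}x_j-\frac{(1+\eps)d}2\Big)
+\Big(\sum_{u\in P}A_{uv}-\frac{(1+\eps)d}2\Big)+\sum_{u\in V\setminus P}A_{uv}(1-x_u).
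\]
Multiply it by $\psi(v)^2z_v$ and apply $\pE$. The first part is nonnegative by (A3). The second is a square times a constant, and the constant is nonnegative because $P$ is a core. The third is a sum of squares. Thus
\[
\pE[\psi(v)^2z_v\delta_v]\le(1-\eps)d\,\pE[\psi(v)^2z_v]\le(1-\eps)d\,\pE[\psi(v)^2].
\]
For the second term of (\ref{e:split}), we have $\sum_{v\in P}\pE[z_v\delta_v]\le\sum_{v\in V}\pE[\delta_v]=d\Delta$. Summing (\ref{e:split}) over $P$ gives
\[
\sum_{v\in P}\pE[\varphi(v)^2\delta_v]\le(1-\eps/2)dE_k+3d\Delta/\eps .
\]
Substitute this in (\ref{e:gap}) and (\ref{e:step}). As $\theta\le\eps/4$, we obtain
\[
E_{k+1}\le(1-\eps/8)E_k+\frac{3\Delta}{2\eps}.
\]
The claim follows by iteration, since $E_0\le n^2\le N^2$.
\end{pf}

The next claim says that an admissible functional can neither deny the existence of many nodes nor give false records to many nodes of $P$. Put
\[
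U=\sum_{v\in V}(1-q_v),\qquad W=\sum_{v\in P}\big(p_v-\pE[z_v]\big).
\]
All terms of these sums are nonnegative, by (A1) and (A4).

\begin{clm}\label{c:forge}
Every admissible $\pE$ satisfies $U,W\le\tau^2(\Delta+\zeta)/2$.
\end{clm}

\begin{pf}
Write $\varphi=\varphi_K$ and $\psi=\varphi-\one$. Suppose that $g\in\cF_2^V$ satisfies $g_v^2=g_v$ for all $v$, and $\pE[\varphi(u)g_v]=0$ whenever $u,v$ are adjacent. Then, since $A\varphi=d\one+A'\psi$,
\[
0=\pE\langle g,A\varphi\rangle=d\,\pE\|g\|^2+\pE\langle g,A'\psi\rangle .
\]
The form $\frac d2\|g\|^2+\langle g,A'\psi\rangle+\frac{\theta^2d}2\|\psi\|^2$ is positive semidefinite. Together with Claim~\ref{c:energy} this gives
\[
\sum_v\pE[g_v]=\pE\|g\|^2\le\theta^2E_K\le\tau^2(\Delta+\zeta)/2 .
\]

We apply this to two vectors $g$. Let $u,v$ be adjacent, and let $x_w$ be one of the monomials that form $\varphi(u)$ in Claim~\ref{c:support}. Then $\rho(w)=c(u)$, and $w$ has depth less than $L$.

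First take $g_v=1-y_v$. By (A2) and (A3), $\pE[x_wg_v]=\pE[x_wz_u(1-y_v)]=0$. This bounds $U$.

Next take $g_v=x_v(1-z_v)$ for $v\in P$, and $g_v=0$ otherwise. If $v\in P$, then $w$ has a child $w'$ with $\rho(w')=c(v)$ and $x_{w'}=x_wx_v$. So $\pE[x_wg_v]=0$ by (A2). Finally, $\pE[g_v]\ge p_v-\pE[z_v]$, because $z_v(1-x_v)$ is a square. This bounds $W$.
\end{pf}

We now use optimality. Put
\[
H=\sum_{v\in P}\max(\tau-p_v,0),\qquad F=\sum_{i\in[N]\setminus V}q_i .
\]

\begin{clm}\label{c:opt}
If $\pE$ maximizes $\Psi$, then $\Delta+2H/\tau^2+F/\tau^2\le6b+\zeta$.
\end{clm}

\begin{pf}
Replace $\pE$ by the admissible functional $(1-\tau)\pE+\tau\pE^*$, and consider the change in each of the three parts of $\Psi$. Recall that $p_i\le1$ for $i\in V\setminus P$, and $p_i\le q_i$ for $i\notin V$.

The sum $\sum_ip_i$ changes by $\tau(|P|-\sum_ip_i)\ge\tau(\Delta-2b-F)$.

For $i\in P$, the term $\min(p_i,\tau)$ becomes $\tau$. For $i\notin P$, it decreases by at most $\tau\min(p_i,\tau)$. So $\sum_i\min(p_i,\tau)$ changes by at least $H-\tau(\tau b+F)$.

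The sum $\sum_iq_i$ changes by $\tau(n-\sum_iq_i)=\tau(U-F)$.

The total change in $\Psi$ is at most zero. Dividing by $\tau$, we get
\[
\Delta+\frac H{\tau^2}+\Big(\frac1{\tau^2}-\frac1\tau-1\Big)F\le3b+\frac U{\tau^2}.
\]
The coefficient of $F$ is at least $1/(2\tau^2)$, and $U/\tau^2\le(\Delta+\zeta)/2$ by Claim~\ref{c:forge}. Rearranging gives the claim.
\end{pf}

\begin{pf}[Proof of Proposition \ref{p:gossip}]
Let $\beta=6b+2\zeta$. By Claims \ref{c:forge} and \ref{c:opt}, we have $H,W\le\tau^2\beta/2$ and $F\le\tau^2\beta$. Each error of $r$ is of one of three kinds.
\begin{itemize}
\item A name $v\in P$ with $p_v<\tau/2$. It contributes at least $\tau/2$ to $H$.
\item A name $v\in P$ with $p_v\ge\tau/2$. Then $\pE[z_v]<2p_v/3$, since otherwise $r$ would output $c(v)$ by (A4). So $v$ contributes at least $\tau/6$ to $W$.
\item A name $i\notin V$ with $p_i\ge\tau/2$. It contributes at least $\tau/2$ to $F$.
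\end{itemize}
The number of errors is therefore at most $(2H+6W+2F)/\tau\le6\tau\beta\le36\tau b+1/4$.

It remains to account for precision. Impose the linear conditions on monomials $g$. Keep $\pE[1]=1$, relax every other linear condition by $\xi$, and relax each semidefinite condition $M\succeq0$ to $M\succeq-\xi I$. The relaxed set is convex and bounded, and it contains a ball of radius $\xi/N^{O(1)}$ around $\pE^*$. The ellipsoid method \cite{GLS} finds a point of this set at which $\Psi$ is within $\xi$ of its maximum over the set, in time polynomial in $N$ and $\log(1/\xi)$. The mixture used in Claim~\ref{c:opt} also lies in the relaxed set. (A node outside $P$ may find no point within the time bound, and it then outputs nothing.)

The total absolute value of the coefficients of $\varphi_k$ at most doubles in each step (\ref{e:walk}), so it is $N^{O(1)}$. The proof thus uses the conditions polynomially many times, with multipliers of polynomial size, and each inequality above remains true up to an additive $N^{O(1)}\xi$. Taking $\xi$ to be a sufficiently small inverse polynomial leaves at most $36\tau b+1/2$ errors. The number of errors is an integer, so it is at most $72\tau b$. By (\ref{e:P}), this is at most $\eta$.
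\end{pf}

\subsection{Reliable transmission}\label{s:trans}

\begin{pf}[Proof of Theorem \ref{t:main}]
We take $R=P$, so the first bound in (\ref{e:main}) is part of (\ref{e:P}). The assumption on $\theta$ gives
\begin{equation}\label{e:eta}
\eta\le4\eta/\eps\le\min\{\eps n/8,\ |B|\}.
\end{equation}

\medskip\noindent\emph{The set-up.}
Run the protocol of Proposition~\ref{p:gossip} with empty messages. Each truthful node obtains a table that assigns lists of neighbors to some names. Run the protocol again, with these tables as the messages. A node $r$ sets $\Gamma_r(i)=\Gamma$ if more than half of the tables it decodes in the second run assign the list $\Gamma$ to $i$. Its directory $D_r$ is the set of names for which $\Gamma_r$ is defined.

Call a name \emph{spoiled} if, in the first run, it is an error of at least $\eps n/4$ nodes of $P$. The set $\Sigma$ of spoiled names has size at most $4\eta/\eps$.

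Let $r\in P$, and let $i$ be an unspoiled name in $P$ or outside $V$. In the second run $r$ decodes at most $n+\eta$ tables. By (\ref{e:P}) and (\ref{e:eta}), at least
\[
|P|-\eps n/4-\eta\ge(1+\eps)n/2>(n+\eta)/2
\]
of them are correctly decoded tables of nodes of $P$ that made no error on $i$. Hence $\Gamma_r(i)=\Gamma(i)$ if $i\in P$, and $i\notin D_r$ if $i\notin V$. In particular $\Phi\subseteq\Sigma\setminus V$.

The set $Z=(V\setminus P)\cup(\Sigma\cap V)$ has size at most $(1/2-3\eps/4)n$, and also at most $3|B|$. By Lemma~\ref{l:core} there is a core $S\subseteq P\setminus\Sigma$ with
\[
|T\setminus S|+|\Phi|\le\kappa|B|+|\Sigma|+\kappa|Z|\le4\kappa|B|+4\eta/\eps\le3000\,\theta\eps^{-2}|B| .
\]
Every $r\in P$ now holds the true list of neighbors of every node of $S$. If the nodes are given $G$, we skip the set-up and take $D_r=V$, $\Gamma_r=\Gamma$ and $S=P$.

\medskip\noindent\emph{A session.}
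Let $k=\lceil\log_2N\rceil$. The nodes first build views for $k$ rounds as in Subsection~\ref{s:decode}, using the messages $m_v$. Let $M_j(v)$ be the view of depth $j$ formed by a truthful node $v$. They then run the protocol of Proposition~\ref{p:gossip} with the messages $M_k(v)$, which have polynomial length.

Fix $r\in P$, and let $\widehat M_k(i)$ be the message it decodes for the name $i$, if any. For $j=k-1,\dots,0$ and $i\in D_r$, the node $r$ computes $\widehat M_j(i)$ by a vote among the $d$ entries of $\Gamma_r(i)$. The entry $u$ votes for the first subtree of the root of $\widehat M_{j+1}(u)$ whose root name is $i$, and abstains if there is none. A view that gets more than $d/2$ votes becomes $\widehat M_j(i)$. Finally $r$ outputs the message in $\widehat M_0(i)$, or a default string if this is undefined.

Let $Y_j$ be the set of $v\in S$ for which $\widehat M_j(v)$ is undefined or differs from $M_j(v)$. Then $|Y_k|\le\eta\le\eps n/8$. If $v\in S$, then every neighbor of $v$ in $S\setminus Y_{j+1}$ votes for $M_j(v)$. Since $S$ is a core, each vertex of $Y_j$ must have at least $\eps d/2$ neighbors in $Y_{j+1}$. By induction and Lemma~\ref{l:mix} with $\gamma=\eps/4$,
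\[
|Y_j|\le16\theta^2\eps^{-2}|Y_{j+1}|\le|Y_{j+1}|/2 .
\]
As $|Y_k|<2^k$, the set $Y_0$ is empty. So $r$ outputs $m_s$ for every $s\in S$.
\end{pf}

\subsection{Agreement}

We use the phase king protocol of Berman, Garay and Perry \cite{BGP}. As in the work of Khanchandani and Wattenhofer \cite{KW}, each node measures its thresholds against its own list of participants.

\begin{pf}[Proof of Theorem \ref{t:agree}]
Apply Theorem~\ref{t:main} with $\eps=1/6$. If $C$ is large enough, then under either hypothesis of the theorem we have $|T\setminus R|\le C\theta^2|B|$ and $|(V\cup\Phi)\setminus S|<n/3$. Put $p=|S|>2n/3$. For a listener $r$, write $n_r=|D_r|=p+f_r$. Then $f_r<p/2$, and hence
\begin{equation}\label{e:king}
f_r<n_r/3<p/2,\qquad 2n_r/3<p,\qquad 2n_r/3-f_r>p/2 .
\end{equation}

Each node keeps a bit, initially its input. There is one phase for each $i\in[N]$, consisting of three sessions.
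\begin{enumerate}
\item Each node sends its bit. A node $r$ \emph{proposes} $a$ if it receives $a$ from at least $2n_r/3$ names. Otherwise it proposes nothing.
\item Each node sends its proposal. If exactly one bit $a$ is received from at least $n_r/3$ names, then $r$ sets its bit to $a$. It is \emph{firm} in this phase if, moreover, $a$ is received from at least $2n_r/3$ names.
\item Each node sends its bit. If $r$ is not firm and $i\in D_r$, then $r$ adopts the bit received from $i$.
\end{enumerate}
After the last phase each node outputs its bit.

By (\ref{e:king}), a value that a listener $r$ receives from $2n_r/3$ names was sent by more than half of the speakers. So in each phase the speakers propose at most one bit. A bit that $r$ receives from $n_r/3$ names in step 2 was proposed by a speaker, so there is at most one such bit. If some listener is firm on $a$, then more than $p/2$ speakers proposed $a$, and all listeners hold $a$ after step 2.

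Consider a phase with $i\in S$. If no listener is firm, all listeners adopt the bit of $i$. If one is firm on $a$, all listeners, including $i$, hold $a$ after step 2 and keep it. In both cases the listeners agree at the end of the phase.

Finally, if all speakers begin a phase with the bit $a$, then all listeners propose $a$ and become firm on $a$. So agreement persists once it is reached, and a unanimous input is preserved.
\end{pf}

\subsection{Lower bounds}

Both parts adapt classical indistinguishability arguments \cite{Dol,PSL}.

\begin{pf}[Proof of Proposition \ref{p:lower}]
(a) Let the corrupt nodes follow the protocol during the set-up, so that its execution does not depend on $B$. Put $t=\lfloor(n-1)/2\rfloor$. For a $t$-set $B$ and distinct $s,r\notin B$, call $(B,s,r)$ \emph{good} if in the first session $r$ outputs $m_s$ for $s$, for all messages and all actions of $B$.

Suppose that $s,r$ are not adjacent and that $B\cup B'=V\setminus\{s,r\}$. We show that $(B,s,r)$ and $(B',s,r)$ are not both good. Run the session with all nodes following the protocol, but with two copies of $s$ holding different messages. Both copies receive everything sent to $s$. The nodes of $B'\setminus B$ hear the first copy, and the nodes of $B$ hear the second. To $r$ this is identical to an execution in which $B$ is corrupt and $s$ is the first copy. It is also identical to one in which $B'$ is corrupt and $s$ is the second copy. So $r$ errs in one of them.

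Choose distinct $s,r$ uniformly at random. Then choose a uniformly random pair of $t$-sets $B,B'$ with union $V\setminus\{s,r\}$, which is possible as $2t\ge n-2$. Each of the two triples is uniformly distributed, and $s,r$ are adjacent with probability at most $d/(n-1)$. Hence a random triple is good with probability at most $\frac12+\frac d{2(n-1)}$, and the same bound holds for some fixed $B$. Every pair of distinct nodes in $S\times R$ gives a good triple.

\medskip\noindent
(b) Put $t=\lceil(n+1)d/(3d+1)\rceil$, the size in the statement. For large $n$ we have $n/4\le t\le n/3$, and $d(n-3t)\le t$. So we can partition $V$ into a set $X$ of size $n-3t$ and sets $V_1,V_2,V_3$ of size $t$, with all neighbors of $X$ lying in $X\cup V_1$.

Given a protocol as in (b), let three players simulate $X\cup V_1$, $V_2$ and $V_3$, respectively. Player $j$ gives its input bit to all its nodes and outputs the majority of the outputs in $V_j$. If player 2 or 3 is faulty, this is an execution with $t$ corrupt nodes. If player 1 is faulty, the other two see an execution in which only $V_1$ is corrupt and the nodes of $X$ have the input of player 2, because $X$ has no edges to $V_2\cup V_3$. Fewer than $n/8\le t/2$ exceptions cannot change any of the majorities. Thus three players achieve Byzantine agreement with one fault, which is impossible \cite{PSL}.
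\end{pf}

\section{General Expanders}\label{s:general}

We pass to a power of the graph, which amplifies the expansion at the cost of a constant factor in the number of corrupt nodes.

\begin{pf}[Proof of Theorem \ref{t:general}]
Add loops to $G$ to make it $2d_0$-regular, and let $A_0$ be the resulting adjacency matrix. It is diagonally dominant, so its eigenvalues are nonnegative. By the discrete Cheeger inequality (see \cite{HLW}), all of them but the largest are at most $2d_0(1-h^2/(8d_0^2))$.

Fix an absolute constant $\theta$ small enough that Theorems~\ref{t:main} and~\ref{t:agree} both apply to $n/4$ corrupt nodes. Choose a constant $k$ with $(1-h^2/(8d_0^2))^k\le\theta$. Then $A_0^k$ is the adjacency matrix of an $(n,d,\lambda)$-graph $\widetilde G$ with $d=(2d_0)^k$ and $\lambda\le\theta d$.

Let $\widetilde B$ be the set of nodes within distance $k$ of $B$ in $G$. Then $|\widetilde B|\le(d_0+1)^k|B|$, which is at most $n/4$ if we take $c_1=(d_0+1)^{-k}/4$. In $k$ rounds every node outside $\widetilde B$ learns its true list of neighbors in $\widetilde G$, since all nodes within distance $k$ of it are truthful. A node that obtains a malformed list uses a default one.

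A round of $\widetilde G$ is simulated by $k$ rounds of $G$. Truthful nodes forward one message along each walk of length at most $k$, cutting it to the prescribed length. Every walk of length $k$ with an endpoint outside $\widetilde B$ contains only truthful nodes. So the simulation is a legal execution on $\widetilde G$ with corrupt set $\widetilde B$. Theorems~\ref{t:main} and~\ref{t:agree} now show that the lost truthful nodes, the phantoms and the exceptions number $O(|\widetilde B|)=O(|B|)$.

For the converse, put $h=\min\{c_1,1/(C_1+1)\}$, and suppose that a set $X$ with $|X|\le n/2$ has fewer than $h|X|$ outgoing edges. Corrupt the set $B$ of its outside neighbors, so that $|B|<h|X|\le c_1n$. If these nodes are silent during a session, no information passes between $X$ and $Y=V\setminus(X\cup B)$. Since every speaker is also a listener, $S$ is disjoint from $X$ or from $Y$. Hence $|T\setminus S|\ge|X|-|B|>C_1|B|$, a contradiction.
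\end{pf}

\section{Discussion and Open Problems}

Knowledge of the graph makes no difference to the limiting thresholds $1/2$ and $1/3$. Our bounds do leave a gap in the lower-order terms. On a Ramanujan graph we lose $O(|B|/d)$ speakers if the graph is known, and $O(|B|/\sqrt d)$ if it is not. The square root comes from the choice of $\tau$, which balances the nodes that the relaxation fails to cover against those whose records it falsifies.

\begin{quest}
On an unknown Ramanujan graph, can the number of lost speakers be made $O(|B|/d)$? Is the threshold for agreement still $1/3-\Theta(1/d)$?
\end{quest}

The protocols are polynomial but far from practical. On the networks of \cite{BM} a message costs only polylogarithmic work.

\begin{quest}
Is there a scheme for all bounded-degree expanders that tolerates a linear number of corrupt nodes with nearly linear work per node? Can the semidefinite program be replaced by a combinatorial decoder?
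\end{quest}

Finally, the results of \cite{AMP} extend to directed graphs. Our walk (\ref{e:walk}) keeps its mass because edges are symmetric, and our views rely on synchronous rounds.

\begin{quest}
Do Theorems~\ref{t:main} and~\ref{t:agree} have analogues for unknown directed expanders? Does Theorem~\ref{t:main} have an analogue for asynchronous networks?
\end{quest}

\begin{thebibliography}{99}
\small

\bibitem{AMP} N. Alon, E. Mossel and R. Pemantle. Distributed corruption detection in networks. \emph{Theory of Computing} 16, 2020. arXiv:1505.05637.

\bibitem{Alw} R. Alweiss. Noisy corruption detection. arXiv:1908.07493.

\bibitem{AKKSTV} S. Arora, S. Khot, A. Kolla, D. Steurer, M. Tulsiani and N. Vishnoi. Unique games on expanding constraint graphs are easy. \emph{STOC}, 2008.

\bibitem{ADP} J. Augustine, F. Dufoulon and G. Pandurangan. Fully-distributed Byzantine agreement in sparse networks. \emph{SODA}, 2025. arXiv:2410.20865.

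\bibitem{APR} J. Augustine, G. Pandurangan and P. Robinson. Fast Byzantine agreement in dynamic networks. \emph{PODC}, 2013.

\bibitem{BM} M. Bafna and D. Minzer. Constant degree networks for almost-everywhere reliable transmission. arXiv:2501.00337.

\bibitem{BMV} M. Bafna, D. Minzer and N. Vyas. Quasi-linear size PCPs with small soundness from HDX. arXiv:2407.12762.

\bibitem{BR} M. Ben-Or and D. Ron. Agreement in the presence of faults, on networks of bounded degree. \emph{Inform. Process. Lett.} 57:329--334, 1996.

\bibitem{BGP} P. Berman, J. Garay and K. Perry. Towards optimal distributed consensus. \emph{FOCS}, 1989.

\bibitem{CGO} N. Chandran, J. Garay and R. Ostrovsky. Improved fault tolerance and secure computation on sparse networks. \emph{ICALP}, 2010.

\bibitem{CPR} S. Chatterjee, G. Pandurangan and P. Robinson. Byzantine-resilient counting in networks. arXiv:2204.11951.

\bibitem{Dol} D. Dolev. The Byzantine generals strike again. \emph{J. Algorithms} 3:14--30, 1982.

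\bibitem{DPPU} C. Dwork, D. Peleg, N. Pippenger and E. Upfal. Fault tolerance in networks of bounded degree. \emph{SIAM J. Comput.} 17:975--988, 1988. Preliminary version in \emph{STOC}, 1986.

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43:439--561, 2006.

\bibitem{JRV} S. Jayanti, S. Raghuraman and N. Vyas. Efficient constructions for almost-everywhere secure computation. \emph{EUROCRYPT}, 2020.

\bibitem{JMR} Y. Jin, E. Mossel and G. Ramnarayan. Being corrupt requires being clever, but detecting corruption doesn't. \emph{ITCS}, 2019. arXiv:1809.10325.

\bibitem{KKK} S. Karmalkar, A. Klivans and P. Kothari. List-decodable linear regression. \emph{NeurIPS}, 2019.

\bibitem{KW} P. Khanchandani and R. Wattenhofer. Byzantine agreement with unknown participants and failures. arXiv:2102.10442.

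\bibitem{KSSV} V. King, J. Saia, V. Sanwalani and E. Vee. Towards secure and scalable computation in peer-to-peer networks. \emph{FOCS}, 2006.

\bibitem{Las} J. B. Lasserre. Global optimization with polynomials and the problem of moments. \emph{SIAM J. Optim.} 11:796--817, 2001.

\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. \emph{Combinatorica} 8:261--277, 1988.

\bibitem{Par} P. Parrilo. \emph{Structured semidefinite programs and semialgebraic geometry methods in robustness and optimization}. PhD thesis, Caltech, 2000.

\bibitem{PSL} M. Pease, R. Shostak and L. Lamport. Reaching agreement in the presence of faults. \emph{J. ACM} 27:228--234, 1980.

\bibitem{PMC} F. Preparata, G. Metze and R. Chien. On the connection assignment problem of diagnosable systems. \emph{IEEE Trans. Electronic Computers} 16:848--854, 1967.

\bibitem{RY} P. Raghavendra and M. Yau. List decodable learning via sum of squares. \emph{SODA}, 2020.

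\bibitem{SS} M. Sipser and D. Spielman. Expander codes. \emph{IEEE Trans. Inform. Theory} 42:1710--1722, 1996.

\bibitem{Up} E. Upfal. Tolerating a linear number of faults in networks of bounded degree. \emph{Inform. and Comput.} 115:312--320, 1994.

\end{thebibliography}

\end{document}
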